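\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem \ref{thm:sphere}}
\newtheorem*{thmB}{Theorem \ref{thm:pic}}
\newtheorem*{thmC}{Theorem \ref{thm:twist}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sn}{\mathbb{S}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Kn}{\mathbf{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\tw}[1]{\langle{\det}^{#1}\rangle}
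\newcommand{\Sdet}{S\langle{\det}\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator*{\colim}{colim}

\title[Finiteness of the $E(n)$-local sphere]{Determinant twists and the finiteness of the $E(n)$-local sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, at every prime $p$ and height $n\geq 1$, that the homotopy groups of the $E(n)$-local sphere are finite in each degree, apart from one copy of $\Z_{(p)}$ in degree zero and finitely many copies of $\Q/\Z_{(p)}$ in negative degrees. We also prove that the Picard group of the $E(n)$-local category is the sum of $\Z$ and a finite $p$-group. Both results rest on a finiteness theorem for the cohomology of the Morava stabilizer group with coefficients twisted by powers of the determinant. We deduce this from a countability theorem in the recent proof of finite generation for the $K(n)$-local sphere.
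\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a height $n\geq 1$. We write $L_n$ for localization at the Johnson--Wilson theory $E(n)$, and $\mathcal{L}_n$ for the category of $E(n)$-local spectra. We write $\Kn=K(n)$ for Morava $K$-theory and $\E=E_n$ for the Morava $E$-theory of the Honda formal group $\Gamma_n$ over $\F_{p^n}$. The automorphism group of $\Gamma_n$ is $\Sn=\Sn_n$, and $\G=\G_n=\Sn\rtimes\Gal(\F_{p^n}/\F_p)$ acts on $\E$. All cohomology of profinite groups is continuous, and $\E_*X$ means $\pi_*L_{\Kn}(\E\wedge X)$.

By Serre's theorem the stable stems are finite in positive degrees. By chromatic convergence, their $p$-localizations are recovered from the tower of spectra $L_nS^0$. Our first question is how much of Serre's finiteness is shared by the stages of this tower. The answer is known from complete calculations at height one \cite{Rav84}, and at height two for odd primes \cite{SY,SW}. These show that copies of $\Q/\Z_{(p)}$ must be allowed in negative degrees.

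Our second question is whether the Picard group of $\mathcal{L}_n$ is finitely generated. Hovey and Sadofsky \cite{HSa} showed that
\[
\Pic(\mathcal{L}_n)\cong\Z\oplus\Pic^0(\mathcal{L}_n),
\]
where $\Z$ is generated by $L_nS^1$ and the elements of $\Pic^0(\mathcal{L}_n)$ have the same $E(n)$-homology comodule as $S^0$. They proved that the second summand is zero if $2p-2>n^2+n$, and that it is $\Z/2$ if $n=1$ and $p=2$. It is $(\Z/3)^2$ if $n=2$ and $p=3$ \cite{GHMR}. Kamiya and Shimomura \cite{KS} bounded it in terms of the $E(n)$-based Adams spectral sequence, but the groups occurring in their bound were not known to be finite in general.

The $\Kn$-local form of the first question is Problem 16.2 of Hovey and Strickland \cite{HSt}. After the rational calculation of Barthel, Schlank, Stapleton and Weinstein \cite{BSSW1}, it was answered in a recent preprint of OpenAI \cite{OAI}. There it is shown that the groups $H^s(\Sn,\E_t/p)$ are finite, and hence that every $\pi_iL_{\Kn}S^0$ is finitely generated over $\Z_p$. One cannot pass from this to $L_nS^0$ by induction on the height, because the fracture square also contains $L_{n-1}L_{\Kn}S^0$. What is needed is control of the fiber $M_nS^0$ of $L_nS^0\to L_{n-1}S^0$, or equivalently of its Brown--Comenetz dual $I_n$.

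The spectrum $I_n$ is invertible in the $\Kn$-local category. This alone does not help: already at height two there are invertible spectra with homotopy groups that are not finitely generated \cite[Theorem 15.1]{HSt}. We have to use the formula of Gross and Hopkins \cite{GH1,Str},
\begin{equation}\label{eq:GH}
\E_*I_n\cong\Sigma^{n^2-n}\E_*\tw{}.
\end{equation}
Here $\det\colon\G\to\Z_p^\times$ is the reduced norm on $\Sn$ and is trivial on the Galois group, and $M\tw{j}$ denotes $M$ with its action multiplied by ${\det}^j$. Our algebraic result is that twists of this kind preserve finiteness.

\begin{thmC}
For all integers $s\geq0$, $t$ and $j$, the groups $H^s(\Sn,\E_t\tw{j}/p)$ and $H^s(\G,\E_t\tw{j}/p)$ are finite.
\end{thmC}

It follows that $I_n$, and every smash power of the determinant sphere $\Sdet$ of \cite{BBGS}, has finitely generated homotopy in each degree (Corollary \ref{cor:invertible}). We then answer both questions, with no restriction on $p$ or $n$.

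\begin{thmA}
The group $\pi_iL_nS^0$ is finite if $i>0$ or $i<-n^2-n$. It is the sum of $\Z_{(p)}$ and a finite group if $i=0$. In the remaining degrees it is the sum of a finite group and finitely many copies of $\Q/\Z_{(p)}$.
\end{thmA}

\begin{thmB}
The group $\Pic(\mathcal{L}_n)$ is the direct sum of $\Z$ and a finite abelian $p$-group.
\end{thmB}

The proof of Theorem \ref{thm:twist} works with one height stratum of Lubin--Tate space at a time. Over the stratum of height $m$, the universal $p$-divisible group is an extension of an \'etale group by a formal group of height $m$. The determinant twist is the top exterior power of the Dieudonn\'e module, and so it does not depend on the extension class. It therefore becomes equivariantly trivial once the two ends of the extension have been trivialized. The covers on which this happens are the ones studied in \cite{OAI}, where their cohomology is shown to be countable. We state that result as Theorem \ref{thm:countable} and do not reprove it. We also take from \cite{OAI} the downward induction on the strata, in which a compact group is shown to be finite by showing that it is countable.

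Two comments on the role of the prime may be useful. At $p=2$ the determinant is trivial modulo $p$, so Theorem \ref{thm:twist} is new only for odd $p$. When $p-1$ divides $n$, and in particular at $p=2$, the group $\Sn$ has $p$-torsion and does not satisfy Poincar\'e duality. To reach the Adams $E_2$-term of $L_nS^0$ we then need a substitute, and this is Lemma \ref{lem:dual}.

\section{Continuous cohomology and the height strata}

We begin with compact coefficients. Let $\Lambda=\F_p[[\Sn]]$, and write $M^\vee$ for the Pontryagin dual of $M$.

\begin{rem}\label{rem:lazard}
The group $\Sn$ is a compact $p$-adic analytic group of dimension $n^2$. We will use the following consequences of Lazard's work \cite{Laz}; see also \cite{SyW} and \cite[\S4]{BGHS}.
\begin{enumerate}
\item The ring $\Lambda$ is Noetherian, so $\F_p$ has a resolution by finitely generated free $\Lambda$-modules. For a compact $\Lambda$-module $M$, the groups
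\[
H^s(\Sn,M)=\Ext^s_\Lambda(\F_p,M)\quad\text{and}\quad H_s(\Sn,M)=\Tor_s^\Lambda(\F_p,M)
\]
are thus computed by complexes of finite powers of $M$ with continuous differentials. They are compact Hausdorff groups, they are finite if $M$ is finite, and $H^s(\Sn,M^\vee)\cong H_s(\Sn,M)^\vee$.
\item There is an open normal uniform subgroup $H\subseteq\Sn$. It has cohomological dimension $n^2$, and $\F_p[\Sn/H]$ has a resolution of finite length by finitely generated free $\Lambda$-modules.
\item We have $\RHom_\Lambda(\F_p,\Lambda)\simeq\F_p[-n^2]$. The action of $\Sn$ on the right-hand side is given by the determinant of the adjoint representation, and is trivial.
\end{enumerate}
\end{rem}

The next lemma would follow from Poincar\'e duality if $\Sn$ had no $p$-torsion. In general we use Koszul objects, in the manner of Benson, Carlson and Robinson \cite{BCR}.

\begin{lem}\label{lem:dual}
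Let $M$ be a compact $\Lambda$-module such that $H^s(\Sn,M)$ is finite for all $s$. Then $H^s(\Sn,M^\vee)$ is finite for all $s$.
\end{lem}

\begin{proof}
Put $Q=\Sn/H$. Choose a homogeneous system of parameters $z_1,\dots,z_r$ in $H^*(Q,\F_p)$, of degrees $d_i>0$. In the bounded derived category of $\F_p[Q]$, set $X_0=\F_p$ and define $X_i$ by the triangle
\[
X_{i-1}[-d_i]\xrightarrow{\ z_i\ }X_{i-1}\longrightarrow X_i.
\]
The support variety of $X_r$ is the common zero locus of the $z_i$, which is the origin. Hence $X_r$ is a perfect complex of $\F_p[Q]$-modules \cite[Chapter 5]{Ben}. By Remark \ref{rem:lazard}(2), it is also perfect over $\Lambda$.

Now let $T_i=\RHom_\Lambda(X_i,\Lambda)\otimes^{L}_\Lambda M$. There are exact sequences
\begin{equation}\label{eq:koszul}
H^{s+d_i-1}(T_{i-1})\longrightarrow H^s(T_i)\longrightarrow H^s(T_{i-1})\longrightarrow H^{s+d_i}(T_{i-1}).
\end{equation}
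By Remark \ref{rem:lazard}(3), $H^s(T_0)\cong H_{n^2-s}(\Sn,M)$. This vanishes for $s>n^2$, so \eqref{eq:koszul} shows that $H^s(T_i)=0$ for all $i$ when $s$ is large.

Since $X_r$ is perfect, $T_r\simeq\RHom_\Lambda(X_r,M)$. As $X_r$ is built from finitely many shifts of $\F_p$, our hypothesis implies that every $H^s(T_r)$ is finite. Suppose that every $H^s(T_i)$ is finite. Then the last map of \eqref{eq:koszul} has finite kernel, and descending induction on $s$ shows that every $H^s(T_{i-1})$ is finite. We conclude that the groups $H_*(\Sn,M)$ are finite in each degree, and Remark \ref{rem:lazard}(1) finishes the proof.
\end{proof}

We turn to the strata. Recall that $\E_*=W(\F_{p^n})[[u_1,\dots,u_{n-1}]][u^{\pm1}]$ with $u$ in degree $-2$. The module $\E_2$ is equivariantly isomorphic to the module of invariant differentials of the universal deformation $F$ of $\Gamma_n$. For $1\leq m<n$, the ideal $(p,u_1,\dots,u_{m-1})$ is invariant, and $v_m=u_mu^{1-p^m}$ is invariant modulo this ideal.

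Let $k$ be a finite field containing $\F_{p^m}$ for all $m\leq n$. We may enlarge it at will. Define
\[
A_m=k[[u_m,\dots,u_{n-1}]]\quad(1\leq m\leq n),\qquad B_m=A_m[u_m^{-1}]\quad(1\leq m<n).
\]
Thus $A_1=k\otimes_{\F_{p^n}}\E_0/p$ and $A_n=k$. The group $\Sn$ acts $k$-linearly on all of these rings. We write $\mm$ for the maximal ideal of $A_m$.

\begin{defn}\label{def:localized}
A \emph{localized module} over $B_m$ is a finitely generated $B_m$-module $N$ with a semilinear action of $\Sn$ which contains a lattice. By a \emph{lattice} we mean an $\Sn$-stable finitely generated $A_m$-submodule $N_0$, with $N_0[u_m^{-1}]=N$, on which the action is $\mm$-adically continuous. We set
\[
H^s(\Sn,N)=\colim_a H^s(\Sn,u_m^{-a}N_0).
\]
\end{defn}

Any lattice is contained in $u_m^{-a}N_0$ for some $a$, so these groups do not depend on $N_0$. They are computed by continuous cochains with bounded denominators, which is the convention of \cite{OAI}.

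\begin{rem}\label{rem:les}
If $N'$ is an $\Sn$-stable $B_m$-submodule of a localized module $N$, then $N'$ and $N/N'$ are localized modules, with lattices $N_0\cap N'$ and the image of $N_0$. These three lattices form a short exact sequence of compact modules, and continue to do so after multiplication by $u_m^{-a}$. Passing to the colimit, we see that a short exact sequence of localized modules gives a long exact sequence in cohomology.
\end{rem}

Let $\cG$ be the $p$-divisible group of $F$, regarded over $\operatorname{Spec}A_1$. The action of $\Sn$ on $A_1$ lifts to $\cG$. Over $B_m$ the \'etale rank of $\cG$ is constant, so by \cite[Chapter II]{Mes} there is a canonical exact sequence of $p$-divisible groups
\begin{equation}\label{eq:conn-et}
0\longrightarrow\cG^\circ\longrightarrow\cG_{B_m}\longrightarrow\cG^{\et}\longrightarrow0.
\end{equation}
Here $\cG^\circ$ is the $p$-divisible group of the height $m$ formal group $F_{B_m}$, and $\cG^{\et}$ is \'etale of height $n-m$. Being canonical, the sequence is $\Sn$-equivariant.

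\begin{defn}\label{def:tower}
Let $B_{m,\infty}$ be the $B_m$-algebra which classifies pairs of isomorphisms
\begin{equation}\label{eq:marking}
\Gamma_m\cong F,\qquad \Z_p^{n-m}\cong T_p\cG^{\et}.
\end{equation}
It is a pro-Galois extension of $B_m$ with group $\Pi_m=\Sn_m\times\GL_{n-m}(\Z_p)$. For an open normal subgroup $U\subseteq\Pi_m$, the \emph{marking cover} $B_{m,U}$ is the corresponding finite \'etale Galois extension of $B_m$. Thus $B_{m,\infty}=\colim_UB_{m,U}$.
\end{defn}

The group $\Sn$ acts on $B_{m,\infty}$ by transport of structure. This means that the universal isomorphisms \eqref{eq:marking} are equivariant when $\Sn$ acts trivially on $\Gamma_m$ and on $\Z_p^{n-m}$. The action commutes with that of $\Pi_m$ and makes each $B_{m,U}$ a localized module.

Here is the result we import. It is the countability theorem at a fixed marking level, which is the central step of \cite{OAI}; see \S1.3 of that paper for the statement and a guide to its proof.

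\begin{thm}[\cite{OAI}]\label{thm:countable}
Let $k$ be sufficiently large and let $1\leq m<n$. For every sufficiently small open normal subgroup $U\subseteq\Pi_m$, the groups $H^s(\Sn,B_{m,U})$ are countable for all $s$.
\end{thm}

We will apply it in the following form.

\begin{prop}\label{prop:descent}
Let $N$ be a localized module which is free of rank one over $B_m$. Suppose that $B_{m,\infty}\otimes_{B_m}N$ has an $\Sn$-invariant generator. Then $H^s(\Sn,N)$ is countable for all $s$.
\end{prop}

\begin{proof}
The generator lies in $N_U=B_{m,U}\otimes_{B_m}N$ for all small $U$. Since $B_{m,U}\to B_{m,\infty}$ is faithfully flat, it is an invariant generator of $N_U$. Hence $N_U\cong B_{m,U}$ as localized modules. Choose $U$ small enough for Theorem \ref{thm:countable} to apply, so that $N_U$ has countable cohomology.

Let $C^\bullet=C^\bullet(\Pi_m/U,N_U)$ be the cochain complex of the finite group $\Pi_m/U$. By Galois descent,
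\[
0\longrightarrow N\longrightarrow C^0\longrightarrow C^1\longrightarrow\cdots
\]
is exact. The actions of $\Sn$ and $\Pi_m$ commute, so this is a complex of localized modules, and each $C^a$ is a finite sum of copies of $N_U$. Let $Z^a$ be the kernel of $C^a\to C^{a+1}$. Remark \ref{rem:les} gives exact sequences
\[
H^{s-1}(\Sn,Z^{a+1})\longrightarrow H^s(\Sn,Z^a)\longrightarrow H^s(\Sn,C^a).
\]
By induction on $s$, the group $H^s(\Sn,Z^a)$ is countable for all $a$. Finally, $Z^0=N$.
\end{proof}

\section{The determinant twist and its cohomology}

To apply Proposition \ref{prop:descent} we need a description of the determinant twist in terms of $\cG$ alone. For a $p$-divisible group $\mathcal{H}$ over an $\F_p$-algebra $R$, let $\mathbb{D}(\mathcal{H})$ be its contravariant Dieudonn\'e crystal, and let $D(\mathcal{H})$ be the value of this crystal on $R$ itself. The crystal is locally free of rank equal to the height of $\mathcal{H}$. Its formation commutes with base change and takes short exact sequences to short exact sequences \cite{BBM}. In particular
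\[
L=\textstyle\bigwedge^n_{A_1}D(\cG)
\]
is a free $A_1$-module of rank one with a semilinear action of $\Sn$.

The following is a mod $p$ form of a theorem of Gross and Hopkins \cite{GH2}. We include the short proof.

\begin{lem}\label{lem:det}
There is an $\Sn$-equivariant isomorphism $L\cong A_1\tw{\epsilon}$, where $\epsilon=\pm1$ depends only on the conventions for the action.
\end{lem}

\begin{proof}
The ring $\widetilde A=W(k)\otimes_{W(\F_{p^n})}\E_0$ is an $\Sn$-equivariant lift of $A_1$. Evaluating $\mathbb{D}(\cG)$ and $\mathbb{D}(\cG^{(p)})$ on $\widetilde A$, we obtain free modules $P$ and $P'$ of rank $n$ with semilinear actions of $\Sn$. The Frobenius and Verschiebung isogenies give equivariant maps $\phi\colon P'\to P$ and $\psi\colon P\to P'$ with $\phi\psi=p$. Since $p$ is a prime element of the domain $\widetilde A$, it follows that $\bigwedge^n\phi=p^a\Phi$ for some $a\geq 0$ and some isomorphism $\Phi$. The map $\Phi$ is equivariant because $\widetilde A$ has no $p$-torsion.

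The module $P'/p$ is the Frobenius pullback of $D(\cG)$. So $\Phi$ reduces to an equivariant Frobenius-semilinear map $\varphi\colon L\to L$ which takes generators to generators. Choose a generator $e$ and write $\varphi(e)=ce$ with $c\in A_1^\times$. Replacing $e$ by $be$ replaces $c$ by $b^{p-1}c$. Every element of $1+\mm$ is a $(p-1)$st power, so we may assume that $c\in k^\times$.

For $g\in\Sn$ write $ge=\chi(g)e$. The equation $\varphi(ge)=g\varphi(e)$ reads $\chi(g)^pc=c\chi(g)$, and so $\chi(g)\in\F_p^\times$. Thus $\chi$ is a character, and it can be computed modulo $\mm$. There it is the determinant of the action of $\Sn$ on $D(\Gamma_n)$. This is the reduced norm modulo $p$, or its inverse.
\end{proof}

The sign will not matter, since we treat all powers of the determinant together. For integers $t$ and $j$, put
\[
A_m(t,j)=A_m\otimes_{\E_0}\E_{2t}\tw{j},\qquad B_m(t,j)=B_m\otimes_{\E_0}\E_{2t}\tw{j}.
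\]
The second of these is a localized module, and the first is a lattice in it.

\begin{prop}\label{prop:trivial}
For $1\leq m<n$ and all $t$ and $j$, the module $B_{m,\infty}\otimes_{B_m}B_m(t,j)$ has an $\Sn$-invariant generator.
\end{prop}

\begin{proof}
Among free modules of rank one, the property of having an invariant generator is preserved by tensor products and duals. By Lemma \ref{lem:det}, it is therefore enough to treat $B_{m,\infty}\otimes_{\E_0}\E_2$ and $B_{m,\infty}\otimes_{A_1}L$.

For the first, take a nonzero invariant differential on $\Gamma_m$ defined over $k$, and transport it to $F$ along the equivariant isomorphism $\Gamma_m\cong F$ of \eqref{eq:marking}.

For the second, apply $D$ to \eqref{eq:conn-et} and take top exterior powers. This gives an equivariant isomorphism
\[
B_m\otimes_{A_1}L\cong\textstyle\bigwedge^mD(\cG^\circ)\otimes_{B_m}\bigwedge^{n-m}D(\cG^{\et}).
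\]
Over $B_{m,\infty}$, the isomorphisms \eqref{eq:marking} identify $\cG^\circ$ and $\cG^{\et}$ equivariantly with the base changes from $k$ of $\Gamma_m[p^\infty]$ and $(\Q_p/\Z_p)^{n-m}$. As $D$ commutes with base change, we obtain
\[
B_{m,\infty}\otimes_{A_1}L\cong B_{m,\infty}\otimes_k
\Big(\textstyle\bigwedge^mD(\Gamma_m[p^\infty])\otimes_k\bigwedge^{n-m}D((\Q_p/\Z_p)^{n-m})\Big).
\]
The term in parentheses is a one-dimensional $k$-vector space on which $\Sn$ acts trivially. Any basis vector is the required generator.
\end{proof}

We can now prove the algebraic finiteness theorem.

\begin{thm}\label{thm:twist}
For all integers $s\geq0$, $t$ and $j$, the groups $H^s(\Sn,\E_t\tw{j}/p)$ and $H^s(\G,\E_t\tw{j}/p)$ are finite.
\end{thm}

\begin{proof}
We show by descending induction on $m$ that $H^s(\Sn,A_m(t,j))$ is finite for all $s$, $t$ and $j$. For $m=n$ the coefficients are finite, and Remark \ref{rem:lazard}(1) applies.

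Let $m<n$, and put $N_a=u_m^{-a}A_m(t,j)\subseteq B_m(t,j)$. For $a\geq1$, multiplication by the invariant element $v_m^a$ gives an equivariant isomorphism
\[
N_a/N_{a-1}\cong A_{m+1}\big(t+a(p^m-1),j\big).
\]
By the inductive hypothesis, each map $H^s(\Sn,N_{a-1})\to H^s(\Sn,N_a)$ has finite kernel. Hence the kernel of
\[
H^s(\Sn,A_m(t,j))\longrightarrow\colim_aH^s(\Sn,N_a)=H^s(\Sn,B_m(t,j))
\]
is a countable union of finite groups. The target is countable by Propositions \ref{prop:descent} and \ref{prop:trivial}. So the source is countable. It is also a compact Hausdorff group, by Remark \ref{rem:lazard}(1). The Baire category theorem then gives it an isolated point, so it is discrete and therefore finite. This completes the induction.

For $m=1$ we have
\[
H^s(\Sn,A_1(t,j))\cong k\otimes_{\F_{p^n}}H^s(\Sn,\E_{2t}\tw{j}/p),
\]
and $\E_*$ vanishes in odd degrees. This proves the claim for $\Sn$. The claim for $\G$ follows from the Lyndon--Hochschild--Serre spectral sequence, since $\G/\Sn$ is finite.
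\end{proof}

\begin{rem}\label{rem:vanishing}
We pass to homotopy using two spectral sequences. For an $E(n)$-local spectrum $X$ there is the Adams spectral sequence
\begin{equation}\label{eq:ass}
\Ext^{s,t}_{E(n)_*E(n)}(E(n)_*,E(n)_*X)\Longrightarrow\pi_{t-s}X.
\end{equation}
For a $\Kn$-local spectrum $X$ with $\E_*X$ finitely generated over $\E_*$ there is its $\Kn$-local analogue \cite{DH,BH},
\begin{equation}\label{eq:dss}
H^s(\G,\E_tX)\Longrightarrow\pi_{t-s}X.
\end{equation}
It is a consequence of the work of Hopkins and Ravenel on the smash product theorem that both converge strongly, and that there is an integer $r_0$ with $E_r^{s,*}=0$ whenever $r,s\geq r_0$. See \cite[Chapter 8]{Rav92}, \cite[\S5]{HSa} and \cite[Corollary 4.4, Theorem 4.18 and Proposition 10.10]{Mat}. In particular, each $\pi_iX$ has a finite filtration whose quotients are subquotients of the groups $E_2^{s,s+i}$.
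\end{rem}

\begin{cor}\label{cor:invertible}
Let $X$ be a $\Kn$-local spectrum with $\E_*X\cong\Sigma^a\E_*\tw{j}$ as Morava modules, for some integers $a$ and $j$. Then every $\pi_iX$ is a finitely generated $\Z_p$-module. This applies to $I_n$ and to all positive and negative smash powers of $\Sdet$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:twist} and \eqref{eq:dss}, the groups $\pi_i(X/p)$ are finite. Hence so are their subgroups $(\pi_iX)/p$. As $X$ is $p$-complete, $\pi_iX$ is derived $p$-complete. Choose a map $\Z_p^r\to\pi_iX$ which is onto modulo $p$. Its cokernel is derived $p$-complete and $p$-divisible, and so is zero. The last sentence follows from \eqref{eq:GH} and from the isomorphism $\E_*\Sdet\cong\E_*\tw{}$ of \cite{BBGS}.
\end{proof}

\section{The $E(n)$-local sphere and its Picard group}

We now dualize and assemble the heights. The following conditions on a $p$-power torsion abelian group are equivalent: it is Artinian; its subgroup of elements killed by $p$ is finite; it is the sum of a finite group and finitely many copies of $\Q/\Z_{(p)}$. Artinian groups are closed under subquotients and extensions, and an Artinian group of bounded exponent is finite.

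Write $\E_*/I^\infty$ for the discrete $\G$-module $\E_*/(p^\infty,u_1^\infty,\dots,u_{n-1}^\infty)$.

\begin{prop}\label{prop:mono}
The group $H^s(\G,\E_t/I^\infty)$ is Artinian for all $s$ and $t$. It is finite if $t\neq0$ or $s>n^2$.
\end{prop}

\begin{proof}
We may assume that $t$ is even. There is an exact sequence
\begin{equation}\label{eq:socle}
0\longrightarrow J_t\longrightarrow\E_t/I^\infty\xrightarrow{\ p\ }\E_t/I^\infty\longrightarrow0,
\end{equation}
where $J_t=\E_t/(p,u_1^\infty,\dots,u_{n-1}^\infty)$. Let $\Omega^{n-1}$ be the module of continuous differential forms of top degree on $\E_0$ over $W(\F_{p^n})$. The residue pairing identifies $J_t$, as an $\Sn$-module, with the Pontryagin dual of $(\E_{-t}\otimes_{\E_0}\Omega^{n-1})/p$. Moreover $\Omega^{n-1}\cong\E_{2n}\tw{\pm1}$. These two facts are the algebraic part of Gross--Hopkins duality \cite{GH1,Str}. Thus
\[
J_t\cong\big(\E_{2n-t}\tw{\pm1}/p\big)^\vee.
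\]

By Theorem \ref{thm:twist} and Lemma \ref{lem:dual}, every $H^s(\Sn,J_t)$ is finite. Hence so is every $H^s(\G,J_t)$. The group $H^s(\G,\E_t/I^\infty)$ is $p$-power torsion, since the coefficients are discrete and $p$-power torsion. By \eqref{eq:socle}, its subgroup of elements killed by $p$ is a quotient of $H^s(\G,J_t)$. It is therefore Artinian.

It remains to bound the exponent in the two stated cases. The central element $1+p\in\G$ acts trivially on cohomology, and acts on the coefficients by the scalar $(1+p)^{\pm t/2}$. So the cohomology is killed by $(1+p)^{|t|/2}-1$, which is nonzero if $t\neq0$. If $s>n^2$, then the subgroup $H$ of Remark \ref{rem:lazard}(2) has no cohomology in degree $s$. By transfer, the cohomology of $\G$ is then killed by $[\G:H]$.
\end{proof}

Let $\mathcal{E}^{s,t}=\Ext^{s,t}_{E(n)_*E(n)}(E(n)_*,E(n)_*)$ be the $E_2$-term of \eqref{eq:ass} for $L_nS^0$.

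\begin{prop}\label{prop:ext}
We have $\mathcal{E}^{0,0}=\Z_{(p)}$, and $\mathcal{E}^{s,t}$ is Artinian for $(s,t)\neq(0,0)$. It is finite if $t\neq0$ or $s>n^2+n$.
\end{prop}

\begin{proof}
Consider the chromatic resolution \cite{MRW}, which for $E(n)$ has finite length:
\[
0\longrightarrow E(n)_*\longrightarrow M^0\longrightarrow\cdots\longrightarrow M^n\longrightarrow0,
\]
with $M^h=v_h^{-1}E(n)_*/(p^\infty,\dots,v_{h-1}^\infty)$ and $v_0=p$. It gives $\mathcal{E}^{s,t}$ a finite filtration whose quotients are subquotients of the groups
\[
\Ext^{s-h,t}_{E(n)_*E(n)}(E(n)_*,M^h),\qquad 0\leq h\leq n.
\]
For $h=0$ this group is $\Q$ if $(s,t)=(0,0)$ and is zero otherwise. For $h\geq1$, the change of rings theorems of Hovey and Sadofsky \cite{HSa} and of Morava \cite{Dev} identify it with
\[
H^{s-h}\big(\G_h,(E_h)_t/I^\infty\big).
\]
Now apply Proposition \ref{prop:mono} at each height $h\leq n$, noting that $s>n^2+n$ implies $s-h>h^2$. Finally, $\mathcal{E}^{0,0}$ is a $\Z_{(p)}$-subalgebra of $\Q$. It is contained in $E(n)_0$, where $p$ is not invertible, so it is $\Z_{(p)}$.
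\end{proof}

\begin{thm}\label{thm:sphere}
The group $\pi_iL_nS^0$ is finite if $i>0$ or $i<-n^2-n$. It is the sum of $\Z_{(p)}$ and a finite group if $i=0$. In the remaining degrees it is the sum of a finite group and finitely many copies of $\Q/\Z_{(p)}$.
\end{thm}

\begin{proof}
By Remark \ref{rem:vanishing}, $\pi_iL_nS^0$ has a finite filtration whose quotients are subquotients of the groups $\mathcal{E}^{s,s+i}$. By Proposition \ref{prop:ext}, the only one of these which can be infinite is $\mathcal{E}^{-i,0}$, and then only if $0\leq-i\leq n^2+n$. If $i<0$ this group is Artinian, and hence so is $\pi_iL_nS^0$. If $i=0$, the edge map $\pi_0L_nS^0\to\mathcal{E}^{0,0}=\Z_{(p)}$ has finite kernel and is split by the unit.
\end{proof}

\begin{cor}\label{cor:compact}
Let $X$ and $Y$ lie in the thick subcategory generated by $L_nS^0$. If one of them is rationally trivial, then $[X,Y]$ is finite. In addition, $L_{n-1}L_{\Kn}(S^0/p)$ has finite homotopy groups in every degree.
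\end{cor}

\begin{proof}
The spectra $Z$ for which every $\pi_i(Z/p)$ is finite form a thick subcategory. By Theorem \ref{thm:sphere} it contains $L_nS^0$, and so it contains $Z=F(X,Y)$. This spectrum is compact in $\mathcal{L}_n$ and rationally trivial, so its identity map is killed by some $p^a$. Then $Z$ is a retract of $Z/p^a$, and $\pi_0Z$ is finite.

For the second claim, use the fracture square for $S^0/p$. Its other three corners have finite homotopy groups, by Theorem \ref{thm:sphere} and Corollary \ref{cor:invertible}.
\end{proof}

We come to invertible spectra. The filtration in the next lemma is standard; see \cite{KS} and \cite{GHMR}. We recall the argument to make clear which groups are involved.

\begin{lem}\label{lem:filtration}
There are subgroups $\Pic^0(\mathcal{L}_n)=P_2\supseteq P_3\supseteq\cdots$ such that $P_r=0$ for large $r$ and $P_r/P_{r+1}$ is a subquotient of $\mathcal{E}^{r,r-1}$.
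\end{lem}

\begin{proof}
Write $E_r(X)$ for the spectral sequence \eqref{eq:ass}, and $S$ for $L_nS^0$. Let $X\in\Pic^0(\mathcal{L}_n)$. By \cite[Theorem 2.4]{HSa} there is an isomorphism of comodules $E(n)_*\cong E(n)_*X$. The image of $1$ is a class $\iota_X\in E_2^{0,0}(X)$ which freely generates $E_2(X)$ over $E_2(S)$. It is unique up to a unit of $\Z_{(p)}$. Let $P_r$ be the set of those $X$ for which $\iota_X$ survives to the $E_r$-page.

Suppose inductively that $P_r$ is a subgroup, and let $X\in P_r$. Multiplication by $\iota_X$ commutes with $d_q$ for $q<r$, and so gives an isomorphism $E_r(S)\cong E_r(X)$. We may thus write
\[
d_r(\iota_X)=\tau_r(X)\,\iota_X,\qquad\tau_r(X)\in E_r^{r,r-1}(S),
\]
and $\tau_r(X)$ does not depend on the choice of $\iota_X$. We can take $\iota_{X\wedge Y}=\iota_X\iota_Y$, so the Leibniz rule shows that $\tau_r$ is a homomorphism. Its kernel is $P_{r+1}$, which is therefore a subgroup, and $P_r/P_{r+1}$ is a subquotient of $\mathcal{E}^{r,r-1}$.

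By Remark \ref{rem:vanishing}, the target of $\tau_r$ is zero for $r\geq r_0$. So if $X\in P_{r_0}$, then $\iota_X$ is a permanent cycle. It is represented by a map $S\to X$ which is an isomorphism on $E(n)$-homology, and hence is an equivalence.
\end{proof}

\begin{thm}\label{thm:pic}
The group $\Pic(\mathcal{L}_n)$ is the direct sum of $\Z$ and a finite abelian $p$-group.
\end{thm}

\begin{proof}
For $r\geq2$ the group $\mathcal{E}^{r,r-1}$ has nonzero internal degree, so it is a finite $p$-group by Proposition \ref{prop:ext}. By Lemma \ref{lem:filtration}, so is $\Pic^0(\mathcal{L}_n)$.
\end{proof}

\begin{rem}\label{rem:kappa}
Let $\kappa_n$ be the group of invertible $\Kn$-local spectra with the same Morava module as $S^0$, as in \cite{HMS}. The proof of Lemma \ref{lem:filtration}, applied to \eqref{eq:dss}, gives $\kappa_n$ a finite filtration whose quotients are subquotients of the groups $H^r(\G,\E_{r-1})$ for $r\geq2$. These have bounded exponent, by the action of $1+p$. Their elements killed by $p$ come from the finite groups $H^{r-1}(\G,\E_{r-1}/p)$. Hence $\kappa_n$ is a finite $p$-group as well. In other words, the map from the $\Kn$-local Picard group to the algebraic Picard group, which is computed in \cite{BSSW2}, has finite kernel. Unlike Theorem \ref{thm:pic}, this uses only the untwisted finiteness theorem of \cite{OAI}.
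\end{rem}

\begin{example}
Take $n=1$. There are no open strata to consider, and Theorem \ref{thm:twist} reduces to the finiteness of the cohomology of $\Z_p^\times$ with finite coefficients. The group
\[
H^1(\G_1,\E_0/p^\infty)=\operatorname{Hom}_{\mathrm{cts}}(\Z_p^\times,\Q_p/\Z_p)
\]
contains one copy of $\Q/\Z_{(p)}$. It contributes to $\mathcal{E}^{2,0}$ and accounts for the isomorphism $\pi_{-2}L_1S^0\cong\Q/\Z_{(p)}$ of \cite{Rav84}. So the divisible summands in Theorem \ref{thm:sphere} do occur. They have no effect on Theorem \ref{thm:pic} because they lie in internal degree zero, whereas the invariants $\tau_r$ lie in internal degree $r-1>0$.
\end{example}

\end{document}
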